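\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathbb V}
\newcommand{\Ad}{\mathbf A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fd}{\mathfrak d}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\rad}{rad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Weak approximation on random del Pezzo surfaces]{Weak approximation on random del Pezzo surfaces\\ of degree two and three}
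\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that almost all cubic surfaces, and almost all del Pezzo surfaces of degree $2$, of height at most $A$ over $\Q$ satisfy weak approximation away from the primes $p>A$ whose square divides the discriminant. There are at most $16$ such primes, and even there every point with smooth reduction can be approximated. In particular, on almost all everywhere locally soluble surfaces the rational points are dense in the real locus, and every non-singular solution to every modulus lifts to a rational point. As an application, Vojta's general $abc$ conjecture implies that almost all of these surfaces satisfy weak approximation at all places.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\V=\mathbb A^N$ be the space of forms $f$ of degree $d$ in $n$ variables. We consider two families of surfaces:
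\begin{align*}
S_f&:\ f(x)=0\ \text{ in }\PP^3, & (n,d,N)&=(4,3,20),\\
S_f&:\ f(x)=u^2\ \text{ in }\PP(1,1,1,2), & (n,d,N)&=(3,4,15).
\end{align*}
Their smooth members are the del Pezzo surfaces of degree $3$ and $2$, respectively. The discriminant $\Delta(f)$ is an irreducible polynomial, of degree $32$ in the first case and $27$ in the second. With $\|\cdot\|$ the Euclidean norm, put
\[
\cF_A:=\{f\in\Z^N:\|f\|\leq A\}.
\]
A statement holds for \emph{almost all} $f\in\cF_A$ if it has $o(A^N)$ exceptions as $A\to\infty$. We are interested in the closure of $S_f(\Q)$ in $S_f(\Ad)=\prod_vS_f(\Q_v)$.

Colliot-Th\'el\`ene and Sansuc \cite{CTS} conjectured that this closure is the Brauer--Manin set. By Hilbert's irreducibility theorem the Brauer group is constant for almost all $f$ (see \cite[Proposition~3.4]{PV} for cubic surfaces). One therefore expects almost all $S_f$ to satisfy weak approximation.

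The existence of rational points on random Fano hypersurfaces is now well understood. Browning, Le Boudec and Sawin \cite{BLS} proved that almost all of them satisfy the Hasse principle, leaving out only cubic surfaces, and that case was recently settled by Browning and Zanoli \cite{BZ}. Matsuzawa and Suzuki \cite{MS} studied the average number of points in a prescribed adelic neighbourhood. Such counting arguments supply finitely many points on each surface, so by themselves they cannot determine the closure of $S_f(\Q)$.

For an individual surface with a rational point, the conjecture is known in degree $4$ by work of Salberger and Skorobogatov \cite{SS}. In degree $3$, Swinnerton-Dyer \cite{SD01} proved weak approximation away from the real place and the primes of bad reduction. In degree $2$, Demeio, Streeter and Winter \cite{DSW} proved it away from an unspecified finite set of places, provided that the point is sufficiently general. The omitted places are the ones at which counterexamples occur. For instance, there is a smooth cubic surface with two real components, only one of which contains rational points \cite{SD62}.

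Our purpose is to reach the real place and the bad primes for almost all surfaces. For $f\in\cF_A$ define
\[
S_f(\Ad)^\flat:=\{(Q_v)\in S_f(\Ad): Q_p\text{ reduces to a smooth point modulo $p$ for every }p>A\}.
\]

\begin{theorem}\label{thm:main}
In both families, the following holds for almost all $f\in\cF_A$. If $S_f(\Ad)\neq\varnothing$, then $S_f(\Ad)^\flat$ is non-empty and is contained in the closure of $S_f(\Q)$.
\end{theorem}

Let $E(f)$ be the set of primes $p>A$ with $p^2\mid\Delta(f)$. If $\Delta(f)\neq0$ and $A$ is large, then $E(f)$ has at most $16$ elements for cubic surfaces, and at most $13$ in degree $2$.

\begin{corollary}\label{cor:main}
For almost all $f\in\cF_A$, if $S_f(\Ad)\neq\varnothing$ then the following hold.
\begin{enumerate}
\item The set $S_f(\Q)$ is dense in $\prod_{v\notin E(f)}S_f(\Q_v)$. In particular it is dense in $S_f(\R)$.
\item For every $m\geq2$, every $\Z/m\Z$-point of the smooth locus of $S_f$ is the reduction of a rational point.
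\end{enumerate}
\end{corollary}

Thus, for any given finite set of places, $100\%$ of the surfaces in either family satisfy weak approximation at these places. Theorem~\ref{thm:main} also contains the Hasse principle for almost all $f$, which for cubic surfaces is the theorem of \cite{BZ}.

We do not obtain weak approximation at all places unconditionally. At a prime of $E(f)$ a local point may reduce to a singular point, and our constructions do not reach such points. One expects $E(f)$ to be empty for almost all $f$, but this is an open problem on square-free values of $\Delta$. It follows from Vojta's general $abc$ conjecture, which we recall in Section~\ref{sec:wa}.

\begin{theorem}\label{thm:vojta}
Assume Vojta's general $abc$ conjecture for rational points. Then, in both families, $S_f(\Q)$ is dense in $S_f(\Ad)$ for almost all $f\in\cF_A$.
\end{theorem}

The proof of Theorem~\ref{thm:main} has two parts. The first is a second moment argument in the spirit of \cite{BLS}. As in Zanoli \cite{Zan} and Browning--Zanoli \cite{BZ}, we count only those points at which many short linear forms vanish, and we multiply these forms to control the lattice of surfaces through one or two points. We combine this with a geometric sieve for \emph{pairs} of rational points. A single point will be badly placed modulo some primes, but we find two points which are never badly placed at the same large prime.

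The second part builds from such a pair a rational variety mapping to $S_f$, using the constructions of \cite{SD01,STV,DSW}. We show that this map reaches every $p$-adic point with smooth reduction, for all $p$ beyond a bound that is independent of the surface, including primes of nodal reduction. At the remaining places it reaches an open set whose size is locally uniform in $f$. Finitely many points from the first part then suffice, by compactness.

Section~\ref{sec:gon} contains the lattice estimates and Section~\ref{sec:moment} the second moment argument. The geometric constructions occupy Section~\ref{sec:geometry}. The results stated above are proved in Section~\ref{sec:wa}.

\section{Geometry of numbers}\label{sec:gon}

We treat the two families together. Put $e=0$ for cubic surfaces and $e=1$ in degree $2$. A point over $\Z$ or $\Z_p$ is represented by $P=(x,u)$ with $x$ primitive, where $u=0$ if $e=0$. The equation is then $f(x)=u^2$ in both cases. Write $f(x)=f\cdot\nu(x)$, where $\nu$ is the Veronese map, and write $\lambda_i$ for successive minima. We freely use Minkowski's second theorem, reduced bases, and the fact that a primitive lattice has the same determinant as its orthogonal lattice.

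For primitive $x\in\Z^n$, let $\eta(x)$ be the largest successive minimum of $x^\perp\cap\Z^n$, and put
\[
\Lambda_x=\{f\in\Z^N:f(x)=0\},\qquad \Lambda_{x,y}=\Lambda_x\cap\Lambda_y.
\]
For linearly independent primitive $x,y$, let $G=G(x,y)$ be the greatest common divisor of the coordinates of $x\wedge y$. Then $y\equiv ax\bmod G$ for some integer $a$, and
\[
\fd=\fd(x,y):=\|x\wedge y\|/G
\]
is the determinant of the primitive rank two lattice containing $x$ and $y$. The bounds for the minima in the next lemma are \cite[Lemma~2.1]{BZ} when $d=3$. They build on \cite[Lemma~3.15]{BLS} and \cite[Lemma~2.4]{Zan}.

\begin{lemma}\label{lem:lattices}
The lattice $\Lambda_x$ has determinant $\|\nu(x)\|$, and $\lambda_{N-1}(\Lambda_x)\leq\eta(x)$. The image of $\Z^N$ under $f\mapsto(f(x),f(y))$ is $\{(s,t):t\equiv a^ds\bmod G\}$. Moreover
\[
\det\Lambda_{x,y}=\frac{\|\nu(x)\wedge\nu(y)\|}{G}\asymp(\|x\|\|y\|)^{d-1}\fd,
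\qquad \lambda_{N-2}(\Lambda_{x,y})\ll\eta(x)\eta(y).
\]
\end{lemma}

\begin{proof}
The vector $\nu(x)$ is primitive, which gives $\det\Lambda_x$. To find the image, use $\mathrm{GL}_n(\Z)$ to reduce to $x=(1,0,\dots,0)$ and $y=(a,G,0,\dots,0)$ with $\gcd(a,G)=1$, where the claim is clear. The image has index $G$, which gives the formula for $\det\Lambda_{x,y}$. For its order of magnitude, rotate and rescale to $x=(1,0,\dots,0)$ and $y=(\cos\theta,\sin\theta,0,\dots,0)$. Then $\|\nu(x)\wedge\nu(y)\|\asymp|\sin\theta|$.

Choose $n-1$ independent integral linear forms $l_i$ of norm at most $\eta(x)$ vanishing at $x$, and similarly $l_j'$ for $y$. The multiples of the $l_i$ by monomials span $\Lambda_x\otimes\Q$. The multiples of the $l_il_j'$ by monomials span $\Lambda_{x,y}\otimes\Q$. Indeed, take coordinates in which $x,y$ are the first two basis vectors. Then every monomial other than $X_0^d$ and $X_1^d$ is divisible by some $X_iX_j$ with $i\neq0$ and $j\neq1$. The bounds for the minima follow.
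\end{proof}

We now fix the scales
\[
B=\begin{cases}A^{6/5},&e=0,\\ A^{3/4},&e=1,\end{cases}
\qquad C=(AB^d)^{1/2},\qquad \Theta=\frac{B^nC^e}{\zeta(n)AB^d}.
\]
We shall count points with $\|x\|\asymp B$ and $u\ll C$. Their expected number has order $\Theta\gg A^{1/5}$. Call a primitive vector $x$ \emph{good} if $\eta(x)\leq A^{12/25}$. For good $x$ and $y$, all the successive minima of $\Lambda_x$ and $\Lambda_{x,y}$ are $O(A^{24/25})$.

\begin{lemma}\label{lem:good}
All but $o(B^n)$ primitive vectors $x$ with $\|x\|\ll B$ are good.
\end{lemma}

\begin{proof}
The product of the successive minima of $x^\perp\cap\Z^n$ is $O(B)$. If $x$ is not good, it is therefore orthogonal to a primitive vector $b$ with $\|b\|\ll T:=(BA^{-12/25})^{1/(n-2)}$. Each $b$ accounts for $O(B^{n-1}/\|b\|)$ vectors $x$, so the total is $O(B^{n-1}T^{n-1})$. Finally, $T^{n-1}$ is $A^{27/25}$ if $e=0$ and $A^{27/50}$ if $e=1$. In both cases this is $o(B)$.
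\end{proof}

\begin{lemma}\label{lem:tail}
Let $\varepsilon>0$. Summing over linearly independent primitive $x,y$ with $\|x\|,\|y\|\asymp B$ and $\fd\leq\varepsilon B^2$, we have
\[
\sum_{x,y}\frac{B^2}{G^{e/2}\,\fd}\ll\varepsilon^{1/2}B^{2n}.
\]
\end{lemma}

\begin{proof}
Since $\fd\ll B^2$, we may assume that $\varepsilon\ll1$. By Schmidt \cite{Sch}, there are $O(D^n)$ primitive rank two lattices $L\subset\Z^n$ with $D\leq\det L<2D$. If $L$ contains a pair $x,y$ as above, then it contains $O(B^2/D)$ possible vectors $x$, and $G\ll B^2/D$. Given $L$, $x$ and $G$, the vector $y$ lies in one of two cosets of $\Z x$, which leaves $O(1)$ choices. This range of determinants thus contributes $O(D^n(B^2/D)^{3-e/2})$. This is $O(DB^6)$ if $e=0$ and $O(D^{1/2}B^5)$ if $e=1$. Now sum over dyadic $D\leq\varepsilon B^2$.
\end{proof}

We also need a uniform version of Ekedahl's geometric sieve.

\begin{lemma}[{\cite[Lemma~2.1]{BHB}}]\label{lem:ekedahl}
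Let $T_1,\dots,T_r,H,M\geq2$ and $V=\prod T_i$. Consider finitely many polynomials in $\Z[t_1,\dots,t_r]$ of height at most $H$, with no common factor in this ring. The number of $t\in\Z^r$ with $|t_i|\leq T_i$ at which their values have a common prime factor $p>M$ is
\[
\ll\frac{V\log(VH)}{M\log M}+\frac{V\log(VH)}{\min T_i}.
\]
The implied constant depends only on $r$ and the degrees.
\end{lemma}

We record a consequence. Fix a closed subscheme $Z\subset\mathbb A^r_\Z$ whose generic fibre has codimension at least $2$, and a box with $A^{1/25}\ll T_i\leq A^{O(1)}$. The proportion of points of the box which reduce into $Z$ modulo some prime $p>z$ is
\begin{equation}\label{eq:ekedahl}
O_Z(1/z)+o(1).
\end{equation}
Indeed, each $p\leq A^{1/25}$ contributes $O_Z(p^{-2})$, and Lemma~\ref{lem:ekedahl} handles the larger primes.

\section{The second moment}\label{sec:moment}

Let $\cX\to\V$ be the family of all $S_f$, over $\Z$, and let $\cX^{\sm}$ be the smooth locus of this morphism. Fix an open subscheme $\cX^\circ\subset\cX^{\sm}$, with image $\V^\circ\subset\V$, such that the complement of $\V^\circ$ has codimension at least $2$ over $\Q$. A specific choice is made in Section~\ref{sec:geometry}. Call a pair of points of $S_f$ over a field \emph{useful} if both lie in $\cX^{\sm}$ and at least one lies in $\cX^\circ$.

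Let $\Sigma$ be a finite set of places containing $\infty$, and put $\Q_\Sigma=\prod_{v\in\Sigma}\Q_v$ and $\Z_\Sigma=\R\times\prod_{p\in\Sigma}\Z_p$. For integral $f$ and $P=(x,u)$, we write $f^*$ and $P^*$ for their diagonal images, with the real components rescaled to $f/A$ and $(x/B,u/C)$. This rescaling is an isomorphism $S_f\to S_{f/A}$ over $\R$. The goal of this section is the following result.

\begin{proposition}\label{prop:pairs}
Let $\cO\subset\cX^{\sm}(\Q_\Sigma)$ be open, and let $\cK\subset\Z_\Sigma^N$ be a compact subset of its projection. Consider the $f\in\cF_A$ such that $f^*\in\cK$ and $\cX_f^\circ(\F_p)\neq\varnothing$ for all $p\notin\Sigma$. For all but $o(A^N)$ of them, there are $P_1,P_2\in S_f(\Q)$ such that $(f^*,P_i^*)\in\cO$ and the pair $(P_1,P_2)$ is useful modulo every $p\notin\Sigma$.
\end{proposition}

\subsection*{Equidistribution}

Let $M_\infty=(\R^n\setminus\{0\})\times\R^e$ and $M_p=(\Z_p^n\setminus p\Z_p^n)\times\Z_p^e$. We use Lebesgue measure on $M_\infty$ and $\R^N$, and Haar measure scaled to mass $1$ on $M_p$ and $\Z_p^N$. For $k\in\{1,2\}$, consider the Leray measure
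\[
d\mu_{k,v}=\prod_{i\leq k}\delta\bigl(f(x_i)-u_i^2\bigr)\,df\,dP_1\cdots dP_k
\]
on the set of local solutions with linearly independent $x_i$.

It is explicit if we integrate over $f$ first. At the real place we get Lebesgue measure on the affine space of solutions $f$, divided by $\|\nu(x_1)\|$ or $\|\nu(x_1)\wedge\nu(x_2)\|$. At $p$ we get the invariant probability measure on the coset of solutions, if there is one, multiplied by $|G|_p^{-1}$ when $k=2$. In particular $\mu_{1,p}$ has mass $1$.

For $k=2$, Lemma~\ref{lem:lattices} shows that a solution $f$ exists if and only if
\begin{equation}\label{eq:compatible}
u_2^2\equiv a^du_1^2\pmod G.
\end{equation}
A residue class modulo $G$ has $O(G^{1/2})$ square roots, so this holds for a proportion $O(G^{-e/2})$ of the $u_2$. Also $p^j\mid G$ has probability at most $p^{-j(n-1)}$. Therefore
\begin{equation}\label{eq:mass}
\mu_{2,p}(p\mid G)\ll\sum_{j\geq1}p^{-j(n-2+e/2)}\ll p^{-3/2},
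\qquad \mu_{2,p}(p\nmid G)=1-\frac1{\#\PP^{n-1}(\F_p)}.
\end{equation}
The second mass is shared equally among the solutions modulo $p$ with $p\nmid G$. It follows that the products $\mu_k=\prod_v\mu_{k,v}$ converge.

By a \emph{test function} we mean a continuous, compactly supported function of $f$ and of points $P_i\in\prod_vM_v$ which depends on only finitely many places.

\begin{lemma}\label{lem:equi}
For $k\in\{1,2\}$ and any test function $g$, we have
\[
\lim_{A\to\infty}\frac1{A^N\Theta^k}\sum g(f^*,P_1^*,\dots,P_k^*)=\int g\,d\mu_k.
\]
The sum is over integral solutions of $f(x_i)=u_i^2$ in which the $x_i$ are good and linearly independent.
\end{lemma}

\begin{proof}
By approximation and linearity, we may take $g$ to be a Lipschitz function of the real coordinates times the indicator function of a residue class modulo some $W$.

Let $k=2$, and fix $P_1,P_2$ satisfying \eqref{eq:compatible}. The solutions $f$ form a coset of $\Lambda=\Lambda_{x_1,x_2}$, which has a basis of vectors of length $O(A^{24/25})$. On each coset of $W\Lambda$, the sum over $f$ is thus a Riemann sum of mesh $O(A^{-1/25})$. By Lemma~\ref{lem:lattices},
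\begin{equation}\label{eq:inner}
\sum_fg=\frac{A^{N-2}}{B^{2d}}\Bigl(I(P_1^*,P_2^*)+O\Bigl(A^{-1/25}\frac{B^2}{\fd}\Bigr)\Bigr).
\end{equation}
Here $I=\prod_vI_v$ is the integral of $g$ over $f$ described above, and $I\ll B^2/\fd$. If \eqref{eq:compatible} fails, then both the sum and $I$ vanish. When $e=1$ we have $G\ll B^2\leq C$. So in both cases \eqref{eq:compatible} leaves $O(C^{2e}G^{-e/2})$ pairs $(u_1,u_2)$. By Lemma~\ref{lem:tail}, the error terms in \eqref{eq:inner} add up to $o(A^N\Theta^2)$.

To sum $I$, we truncate it. For $m\geq W$, put
\[
I^{(m)}=\chi\Bigl(\frac{m\|x_1\wedge x_2\|}{B^2}\Bigr)\,I_\infty\prod_{p\leq m}I_p\cdot\mathbf 1_{v_p(G)\leq v_p(m!)},
\]
where $\chi:[0,\infty)\to[0,1]$ is continuous, vanishes near $0$ and equals $1$ on $[1,\infty)$. This is a continuous, compactly supported function of $(P_1^*,P_2^*)$ involving finitely many places. By the equidistribution of primitive vectors and Lemma~\ref{lem:good},
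\[
\sum_{P_1,P_2}I^{(m)}=\Bigl(\frac{B^nC^e}{\zeta(n)}\Bigr)^2\Bigl(\int I^{(m)}\,dP_1\,dP_2+o(1)\Bigr).
\]
We have $I=I^{(m)}$ unless $\fd\ll B^2/m$. The sums of both $I$ and $I^{(m)}$ over $u_1,u_2$ are $O(C^{2e}G^{-e/2}B^2/\fd)$, uniformly in $m$. By Lemma~\ref{lem:tail}, the truncation changes the total by $O(m^{-1/2}B^{2n}C^{2e})$. Finally, $\int I^{(m)}\to\int g\,d\mu_2$ as $m\to\infty$, by \eqref{eq:mass} and the local integrability of $\|x_1\wedge x_2\|^{-1}$ for $n\geq3$.

For $k=1$ the same argument applies to $\Lambda_{x_1}$, and no truncation is needed.
\end{proof}

\subsection*{The large primes}

\begin{lemma}\label{lem:sieve}
Let $k=2$, and let $g\geq0$ be a test function involving only $\infty$ and the primes $p\leq z$. The triples $(f,P_1,P_2)$ which fail to be useful modulo some prime $p>z$ contribute
\[
O\Bigl(z^{-1/2}\int g\,d\mu_2\Bigr)+o(1)
\]
to the normalised sum in Lemma~\ref{lem:equi}. The implied constant depends only on $\cX^\circ$.
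\end{lemma}

\begin{proof}
The solutions $(f,P_1,P_2)$ form a bundle of affine spaces over the open set $x_1\wedge x_2\neq0$ in $\mathbb A_\Z^{2(n+e)}$. Let $\cZ$ be the closed subscheme of this bundle where the pair is not useful. Outside a subset of $\V_\Q$ of codimension $2$, the surface $S_f$ is irreducible, has finitely many singular points, and meets $\cX^\circ$. Moreover $S_f$ is a surface for every $f\neq0$. Hence $\cZ$ has codimension at least $2$ over $\Q$.

By \eqref{eq:mass} and Lemma~\ref{lem:equi}, a single prime $p>z$ therefore contributes $O(p^{-3/2}\int g\,d\mu_2)+o(1)$. We sum this over $z<p\leq z'$. It remains to show that, for fixed $g$, the upper limit of the contribution of the primes $p>z'$ tends to $0$ as $z'\to\infty$.

By \eqref{eq:inner} and Lemma~\ref{lem:tail}, we may restrict to $\fd>\varepsilon B^2$ at a cost of $O_g(\varepsilon^{1/2})$. Given a pair which occurs in the sum, choose one associated form $f_0$ and a reduced basis $(b_i)$ of $\Lambda_{x_1,x_2}$. All associated forms are then among the
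\[
f=f_0+\sum t_ib_i,\qquad |t_i|\leq T_i,
\]
where $T_i\asymp A/\|b_i\|\gg A^{1/25}$ and $\prod T_i\ll_\varepsilon A^{N-2}B^{-2d}$. The pairs lie in a box with $O(B^{2n}C^{2e})$ points. So it suffices to show that the proportion of bad vectors $t$, averaged over this box, is $O(1/z')+o(1)$.

For $j\in\{0,1\}$, let $Z_j\subset\mathbb A_\Z^{2(n+e)}$ be the closure of the set of pairs over which $\cZ$ has codimension at most $j$ in the fibre, together with the locus $x_1\wedge x_2=0$. Over $\Q$, the codimension of $Z_j$ is at least $2-j$. Fix a non-zero integral polynomial $H$ vanishing on $Z_1$. By \eqref{eq:ekedahl}, we may discard the pairs which reduce into $Z_0$ modulo some $p>z'$, and we may also discard those with $H(P_1,P_2)=0$.

For each remaining pair and each $p>z'$, the $t_i$ are coordinates on the fibre modulo $p$. The equations of $\cZ$ become polynomials in $t$ of bounded degree and height $A^{O(1)}$. They have no non-constant common factor, and their common content has no prime factor above $z'$. After removing the content, Lemma~\ref{lem:ekedahl} shows that the primes $p>A^{1/25}$ exclude a proportion $o(1)$ of the $t$.

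A prime $z'<p\leq A^{1/25}$ excludes a proportion $O(p^{-2})$ if $p\nmid H(P_1,P_2)$, and $O(p^{-1})$ otherwise. The second case occurs for a proportion $O(p^{-1})$ of the pairs. On average these primes thus exclude a proportion $O(1/z')$, as required.
\end{proof}

\subsection*{Completion of the proof}

We now prove Proposition~\ref{prop:pairs}. We may assume that $\|f_\infty\|\leq1$ on $\cK$. Take $z$ larger than all the primes in $\Sigma$.

Suppose that $w(f,P)$ is a continuous, compactly supported weight at some finite set of places, and that its support meets the solution set only at smooth points. Put
\[
\sigma_w(f)=\int w(f,P)\,\delta\bigl(f(x)-u^2\bigr)\,dP,
\]
integrating at those places. This is continuous in $f$. By compactness there is such a weight $w'\geq0$ at $\Sigma$, whose support lies in $\|f_\infty\|\leq2$ and meets the solution set only above $\cO$, with $\sigma_{w'}\geq c>0$ on $\cK$. Put $w_\Sigma=w'/\max(\sigma_{w'},c)$.

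For $p\leq z$ outside $\Sigma$, let $w_p'$ be the indicator function of reduction into $\cX^\circ$. By Hensel's lemma, $\sigma_{w_p'}(f)$ depends only on $f$ modulo $p$, and it is positive when $\cX_f^\circ(\F_p)\neq\varnothing$. Put $w_p=w_p'/\sigma_{w_p'}$, with $0/0=0$.

Let $w=w_\Sigma\prod_pw_p$ and $\sigma=\sigma_w$. Then $0\leq\sigma\leq1$, and $\sigma(f^*)=1$ for the forms in the proposition. Define
\[
\cN(f)=\frac1\Theta\sum_{\substack{P=(x,u),\ x\text{ good}\\ f(x)=u^2}}w(f^*,P^*).
\]
Each $P_1$ has at most four partners $P_2$ with $x_2=\pm x_1$. By Lemma~\ref{lem:equi} with $k=1$, these diagonal terms contribute $o(A^N)$ to $\sum_f\cN(f)^2$. For the other terms we use Lemma~\ref{lem:equi} with $k=2$, and we integrate over the points first. This gives
\[
A^{-N}\sum_f\cN(f)^2\to\kappa\int\sigma^2,
\]
where $\kappa=1+O(z^{-1/2})$ is the product of the masses of $\mu_{2,p}$ over $p>z$. Similarly, $A^{-N}\sum\cN(f)\sigma(f^*)$ and $A^{-N}\sum\sigma(f^*)^2$ both tend to $\int\sigma^2$. Since $\int\sigma^2\ll1$ uniformly in $z$, we obtain
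\[
\limsup_{A\to\infty}A^{-N}\sum_f\bigl(\cN(f)-\sigma(f^*)\bigr)^2\ll z^{-1/2}.
\]

Hence $\cN(f)^2\geq1/4$ for the forms in the proposition, with $O(z^{-1/2}A^N)+o(A^N)$ exceptions. By Lemma~\ref{lem:sieve}, with a similar number of exceptions, the pairs which are diagonal or not useful modulo some $p>z$ contribute less than $1/4$ to $\cN(f)^2$. Any other pair of positive weight has the required properties. Since $z$ is arbitrarily large, the proposition follows. \qed

\section{Moving rational points}\label{sec:geometry}

Until the last paragraph of this section we work over a field $k$ of characteristic $0$. Write $S=S_f$, and let $S'$ be its smooth locus. If $e=1$, let $\pi:S\to\PP^2$ be the double cover.

Call $f$ \emph{admissible} if $S$ is smooth, or if $S_{\bar k}$ has a single singular point, which is an ordinary double point lying on a smooth complete rational curve. A general singular member is admissible. For the curve, take a line through the node if $e=0$. If $e=1$, take a component of the preimage of a line which passes through the node of the quartic and is tangent to it elsewhere.

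Call a point $P\in S'$ \emph{ordinary} if, over $\bar k$, the following holds. When $e=0$, it lies on no line of $S$. When $e=1$, its image $\pi(P)$ lies neither on the quartic nor on a line along which $f$ is a square. For admissible $f$ there are finitely many such lines, so the ordinary points form a dense open set. Since $\Delta$ is irreducible, we can choose $\cX^\circ$ as in Section~\ref{sec:moment} so that, in characteristic $0$, it consists of ordinary points of admissible surfaces and $\V^\circ$ contains all forms with $\Delta\neq0$. From now on $f$ is admissible.

\begin{lemma}\label{lem:pi1}
The variety $S'_{\bar k}$ has no non-trivial connected finite \'etale cover.
\end{lemma}

\begin{proof}
We may work over $\mathbb C$. The minimal resolution of $S$ is a rational surface, and hence simply connected. If $S$ is singular, then $\pi_1(S')$ is therefore normally generated by a small loop around the exceptional curve. The strict transform of a smooth rational curve through the node meets the exceptional curve once, transversally. So the loop can be drawn in a copy of $\mathbb C$ inside $S'$, where it is contractible.
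\end{proof}

\subsection*{Two constructions}

We recall the tangent and secant constructions and their analogues in degree $2$; compare \cite{SD01,STV,DSW}. When $e=1$ and $\ell$ is a line transversal to the quartic, $E_\ell=\pi^{-1}(\ell)\subset S'$ is a smooth curve of genus one. We write $h$ for the class of a fibre of $E_\ell\to\ell$.

Let $P\in S'$. If $e=0$, let $\ell\not\subset S$ be a tangent line at $P$, and define $\tau(P,\ell)$ by $S\cdot\ell=2P+\tau(P,\ell)$. If $e=1$, let $\ell$ be a transversal line through $\pi(P)$, and define it by $3P+\tau(P,\ell)\sim2h$ on $E_\ell$. In both cases $\ell$ runs over a dense open subset of a projective line, and $\tau(P,\ell)\in S'$. We allow $\tau(P,\ell)=P$. Two such steps give a morphism
\[
\varphi_P:Y_P\to S',\qquad(\ell_1,\ell_2)\mapsto\tau(\tau(P,\ell_1),\ell_2).
\]
Here $Y_P$ is open in the projectivisation of a rank two vector bundle over an open subset of $\PP^1$. It is thus smooth, and it is $k$-rational if $P\in S'(k)$.

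\begin{lemma}\label{lem:dominant}
If $P$ is ordinary, then $\varphi_P$ is dominant.
\end{lemma}

\begin{proof}
Let $\Gamma_P$ be the closure of the image of $\tau(P,\cdot)$. If $e=0$, this is the tangent plane section, which is an integral cubic curve singular only at $P$.

If $e=1$, take $P=(1:0:0:u)$ with $u\neq0$. Completing the square gives $f=q^2+X_0c_3+c_4$, where $q$ is quadratic, $q(1,0,0)=u$, and $c_i$ is a form of degree $i$ in $X_1,X_2$. The forms $c_3,c_4$ have no common zero, since otherwise $f$ would be a square on a line through $\pi(P)$. The equation $u=q$ cuts out $3P+\tau(P,\ell)$ on $E_\ell$. Hence $\pi(\Gamma_P)$ is the integral quartic $X_0c_3+c_4=0$, whose only triple point is $\pi(P)$.

In both cases a general point $R$ of $\Gamma_P$ is ordinary, and the curve $\Gamma_R$ determines $R$ up to finitely many choices. The closure of the image of $\varphi_P$ thus contains infinitely many curves.
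\end{proof}

Next we define an open set $\Omega\subset S'\times S'$, and a point $t_P(Q)\in S'$ for $(P,Q)\in\Omega$. If $e=0$, we require that $P\neq Q$ and that the line $PQ$ meets $S$ in three distinct points, and $t_P(Q)$ is the third. If $e=1$, we require that $\pi(P)$ and $\pi(Q)$ span a transversal line $\ell$, we define $t_P(Q)$ by
\[
2P+Q+t_P(Q)\sim2h\quad\text{on }E_\ell,
\]
and we further require that $\pi(t_P(Q))\neq\pi(P)$.

Restricting to a general line through the fixed point shows the following. For \emph{every} $P\in S'$, the map $t_P$ is an involution of the dense open set $\{Q:(P,Q)\in\Omega\}$. For \emph{every} $Q\in S'$, the map $s_Q:P\mapsto t_P(Q)$ is defined on a dense open set and is dominant.

Now let $(P_1,P_2)$ be a useful pair over $k$. Let $Y\subset Y_{P_1}\times Y_{P_2}$ be the preimage of $\Omega$, and put
\[
\Psi:Y\to S',\qquad\Psi(y_1,y_2)=t_{\varphi_{P_1}(y_1)}\bigl(\varphi_{P_2}(y_2)\bigr).
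\]
At least one $\varphi_{P_i}$ is dominant. By the two properties just stated, $Y$ is a non-empty smooth $k$-rational variety and $\Psi$ is dominant.

\subsection*{Irreducibility}

The next lemma is proved by moving a branch locus. For related arguments on smooth cubic hypersurfaces, see Koll\'ar \cite{Kol}.

\begin{lemma}\label{lem:irreducible}
Let $\psi:U\to S'$ and $\psi':U'\to S'$ be dominant morphisms from integral varieties over $\bar k$. For general $Q\in S$, the variety
\[
F_Q=\{(b,a)\in U\times U':(\psi(b),Q)\in\Omega,\ t_{\psi(b)}(Q)=\psi'(a)\}
\]
has exactly one irreducible component dominating $S$ via $\psi'$. This component dominates $U'$.
\end{lemma}

\begin{proof}
Put $K=\bar k(S)$. We begin with an observation. Let $M/K$ be a finite Galois extension, and let $K_Q/K$ be finite field extensions, indexed by the points $Q$ of a dense open set. Suppose that each $P\in S'$ is unramified in $K_Q$ for general $Q$. Then $K_Q\otimes_KM$ is a field for general $Q$. Otherwise, since $M$ has finitely many subextensions, some non-trivial one embeds in $K_Q$ for a Zariski dense set of $Q$. It is then unramified at every point of $S'$, contradicting Lemma~\ref{lem:pi1}.

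Let $L$ and $L'$ be the algebraic closures of $K$ in $\bar k(U)$ and $\bar k(U')$, and let $M$ and $M'$ be their Galois closures over $K$.

First apply the observation to $M'$ and the extensions defined by the maps $s_Q$. If $e=0$, these are trivial. If $e=1$, then $s_Q$ acts as a translate of multiplication by $-2$ on each $E_\ell$ through $Q$. It is therefore unramified over $P$ whenever $\pi(P)$ and $\pi(Q)$ span a transversal line, which is the case for general $Q$. We deduce that the pull-back $s_Q^*M'$ is a field for general $Q$.

This pull-back is unramified at $P$ if $(P,Q)\in\Omega$ and $M'$ is unramified at $t_P(Q)$. For fixed $P$ this holds for general $Q$, because $t_P$ is birational. A second application of the observation shows that $M\otimes_Ks_Q^*M'$ is a field. Hence so is $L\otimes_Ks_Q^*L'$.

Since $\bar k(U)/L$ and $\bar k(U')/L'$ are regular extensions, the product of the generic fibres of $s_Q\circ\psi$ and $\psi'$ is irreducible. This product is the generic fibre of $F_Q\to S$, and it surjects onto both factors.
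\end{proof}

\subsection*{Chains}

Let $\cB$ be the $\Z$-scheme of tuples $(f,P_1,P_2,R,Q)$, where $(P_1,P_2)$ is a useful pair and $R,Q$ are smooth points of $S_f$. All the constructions above are algebraic in $(f,P_1,P_2)$. Let $\cW$ be the $\Q$-variety of tuples $(f,P_1,P_2,R;a,b,c)$, with $a,b,c\in Y$, for which each step of
\begin{equation}\label{eq:chain}
Q=t_{\Psi(c)}\,t_{\Psi(b)}\,t_{\Psi(a)}(R)
\end{equation}
is defined. This formula gives a morphism $\cW\to\cB_\Q$, whose smooth locus we call $\cW^\circ$. Both varieties are smooth over the space of tuples $(f,P_1,P_2,R)$. So a point lies in $\cW^\circ$ exactly when $(a,b,c)\mapsto Q$ is smooth there.

\begin{proposition}\label{prop:chains}
Let $(P_1,P_2)$ be a useful pair on $S_f$ over $k$, and let $Q\in S'(k)$.
\begin{enumerate}
\item For some $R\in S'(k)$, the tuple $(f,P_1,P_2,R,Q)$ lifts to $\cW^\circ(k)$.
\item For every $R\in S'(k)$, the fibre of $\cW^\circ$ over this tuple has a geometrically irreducible component.
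\end{enumerate}
\end{proposition}

\begin{proof}
(1) Start a chain at $Q$. Its endpoint is a dominant function on a dense open subset of $Y^3$, so it is smooth at some $k$-point. Let $R$ be the corresponding endpoint. Reversing chains is an automorphism of $\cW$ lying over the automorphism of $\cB_\Q$ that swaps $R$ and $Q$. It therefore preserves $\cW^\circ$, and the reversed chain is the required lift.

(2) Apply Lemma~\ref{lem:irreducible} to $\psi=\Psi$ and $\psi'=s_R\circ\Psi$. Since $Y(k)$ is dense and $s_Q\circ\Psi$ is dominant, we can choose $c\in Y(k)$ so that the conclusion of the lemma holds at $Q'=t_{\Psi(c)}(Q)$. The distinguished component of $F_{Q'}$ is unique, so it is defined over $k$. The map $\psi'$ is smooth at $a$ for all $(b,a)$ in a dense open subset $F$ of this component.

For $(b,a)\in F$, equation \eqref{eq:chain} holds. Its right-hand side is already smooth as a function of $a$, because $t_{\Psi(b)}$ and $t_{\Psi(c)}$ are local isomorphisms. Thus $F$ is a geometrically irreducible $k$-subvariety of the fibre of $\cW^\circ$. The fibre is smooth, so the connected component containing $F$ is geometrically irreducible.
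\end{proof}

We pass to large primes by a standard consequence of the Lang--Weil estimate and Hensel's lemma; see \cite[\S2.2]{DSW}. If every fibre of a smooth morphism of $\Q$-varieties has a geometrically irreducible component, then any model of the morphism is surjective on $\Z_p$-points for all large $p$. This applies to $\cW^\circ\to\cB_\Q$ by Proposition~\ref{prop:chains}, and also to $\cX_\Q^\circ\to\V_\Q^\circ$.

\begin{corollary}\label{cor:large}
There is an absolute constant $p_1$ with the following property. For $p>p_1$, every point of $\cB(\Z_p)$ lifts to $\cW(\Q_p)$, and $\cX_f^\circ(\F_p)\neq\varnothing$ for every $f\in\V^\circ(\F_p)$.
\end{corollary}

\section{Weak approximation}\label{sec:wa}

We first deal with singular reduction at the primes up to $A$.

\begin{lemma}\label{lem:medium}
Let $p$ be odd. If some point of $S_f(\Q_p)$ has singular reduction, then $p^2\mid\Delta(f)$. For $p_0\geq2$, the number of $f\in\cF_A$ having such a point for some $p_0<p\leq A$ is $O(A^N/p_0+A^N/\log A)$.
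\end{lemma}

\begin{proof}
At such a point $(x,u)$ we have $p\mid u$, and so
\[
\nabla f(x)\equiv0\bmod p,\qquad f(x)\equiv0\bmod p^2.
\]
The hypersurface $f=0$ over $\Z_p$ is then not regular. It is regular whenever $v_p(\Delta(f))\leq1$, by \cite[Theorem~1.1]{PS}, which gives the first claim.

The congruences depend only on the image of $x$ in $\PP^{n-1}(\F_p)$. Suppose for instance that $x_0=1$. In terms of the other coefficients of $f$, they determine the $n-1$ coefficients of the $X_0^{d-1}X_i$ modulo $p$, and then that of $X_0^d$ modulo $p^2$. Summing over the $O(p^{n-1})$ points, we see that a prime $p\leq A$ accounts for $O(A^N/p^2+A^{N-1})$ forms. Now sum over $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\varepsilon>0$. By \eqref{eq:ekedahl} and Lemma~\ref{lem:medium}, we can choose $p_0>p_1$ such that, for large $A$, all but $\varepsilon A^N$ forms $f\in\cF_A$ satisfy the following:
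\begin{enumerate}
\item[(a)] $f$ reduces into $\V^\circ$ modulo every $p>p_0$;
\item[(b)] every point of $S_f(\Q_p)$ has smooth reduction, for $p_0<p\leq A$.
\end{enumerate}
Let $\Sigma$ consist of $\infty$ and the primes $p\leq p_0$, and put
\[
\cK_0=\{f\in\Z_\Sigma^N:\|f_\infty\|\leq1,\ |\Delta(f_v)|_v\geq c\text{ for }v\in\Sigma\}.
\]
If $c>0$ is small enough, then $f^*\in\cK_0$ for all but $\varepsilon A^N$ forms $f\in\cF_A$. The set $\mathcal C$ of all $(f,Q)\in\cX(\Q_\Sigma)$ with $f\in\cK_0$ is compact.

Take $(f,Q)\in\mathcal C$. At each $v\in\Sigma$ the surface is smooth and has a $\Q_v$-point, so its $\Q_v$-points are Zariski dense. We can therefore choose $(f,P)\in\cX^\circ(\Q_\Sigma)$. By Proposition~\ref{prop:chains}(1), there is $R$ such that $(f,P,P,R,Q)$ lifts to $\cW^\circ(\Q_\Sigma)$. Smooth morphisms are open on local points. Hence $(f,P)$, $(f,R)$ and $(f,Q)$ have open neighbourhoods $\cO$, $\cO'$ and $\cU$ in $\cX^{\sm}(\Q_\Sigma)$ such that
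\begin{equation}\label{eq:open}
\text{every point of }\ \cO\times_\V\cO\times_\V\cO'\times_\V\cU\ \text{ lifts to }\cW(\Q_\Sigma).
\end{equation}
The projections of $\cO$ and $\cO'$ to $\V(\Q_\Sigma)$ are open. We replace $\cU$ by a smaller compact neighbourhood of $(f,Q)$ in $\mathcal C$, whose projection $\cK$ lies in both. Finitely many such sets $\cU$ cover $\mathcal C$, and all these choices are independent of $A$. Apply Proposition~\ref{prop:pairs} to the finitely many resulting pairs $(\cO,\cK)$ and $(\cO',\cK)$, and discard the $o(A^N)$ exceptional forms.

Let $f\in\cF_A$ be one of the remaining forms, satisfying (a), (b) and $f^*\in\cK_0$. By Corollary~\ref{cor:large}, we have $\cX_f^\circ(\F_p)\neq\varnothing$ for all $p\notin\Sigma$. Let $(Q_v)\in S_f(\Ad)$. After rescaling at the real place, its $\Sigma$-component lies in one of the sets $\cU$. Proposition~\ref{prop:pairs} gives rational points $P_1,P_2$ in the corresponding $\cO$ which form a useful pair modulo every $p\notin\Sigma$. It also gives a rational point $R$ in $\cO'$ with smooth reduction at every $p\notin\Sigma$. In particular $R\in S_f(\Ad)^\flat$, so this set is non-empty.

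Now suppose that $(Q_v)\in S_f(\Ad)^\flat$. We claim that $(f,P_1,P_2,R,Q_v)$ lifts to $\cW(\Q_v)$ for every place $v$. For $v\in\Sigma$ this follows from \eqref{eq:open}, since the real rescaling respects our constructions. For $p\notin\Sigma$ the point $Q_p$ has smooth reduction, by (b) if $p\leq A$ and by assumption if $p>A$. The tuple then lies in $\cB(\Z_p)$, and Corollary~\ref{cor:large} applies.

The fibre of $\cW$ over $(f,P_1,P_2,R)$ is open in $Y^3$. It is smooth and $\Q$-rational, so it satisfies weak approximation. Given a finite set of places, we approximate the local lifts there by a rational point of this fibre. Its image under \eqref{eq:chain} is a point of $S_f(\Q)$ that approximates the $Q_v$.

The theorem thus fails for at most $2\varepsilon A^N+o(A^N)$ forms, and $\varepsilon$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Lemma~\ref{lem:medium}, the definition of $S_f(\Ad)^\flat$ imposes no condition outside $E(f)$. This gives (1). For (2), lift the given point at each $p\mid m$ by Hensel's lemma, and use an element of $S_f(\Ad)^\flat$ at the other places.
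\end{proof}

Finally, we recall Vojta's conjecture \cite[Conjecture~2.3]{Voj} for rational points. Let $X$ be a smooth projective variety over $\Q$, let $D$ be a normal crossings divisor and $H$ a big divisor, and let $\varepsilon>0$. The conjecture states that, outside a proper closed subset, the truncated counting function satisfies
\[
N^{(1)}(D,\cdot)\geq h_{K_X+D}-\varepsilon h_H-O(1)\quad\text{on }X(\Q).
\]

\begin{proof}[Proof of Theorem~\ref{thm:vojta}]
By Corollary~\ref{cor:main}, it suffices to show that $\mathcal E=\{f\in\cF_A:E(f)\neq\varnothing\}$ has $o(A^N)$ elements. Fix $m\geq1$, and consider the square-free form
\[
\Phi(f,g)=\prod_{i=1}^m\Delta(f+ig)
\]
on $\PP^{2N-1}$. Choose coprime forms $\Phi_1,\Phi_2$ of a common degree $r$ that vanish on the singular locus of $\Phi=0$.

We apply the conjecture to a log resolution of $\Phi=0$, with $D$ the reduced preimage of this divisor, $H$ the pull-back of a hyperplane and $\varepsilon=1$. The exceptional divisors lie over $\Phi_1=\Phi_2=0$. Hence, for primitive $\xi=(f,g)$ outside a proper closed subset,
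\[
\log\rad\Phi(\xi)\geq(\deg\Phi-2N-1)\log\|\xi\|
-O\Bigl(1+\log\gcd(\Phi_1(\xi),\Phi_2(\xi))+\log^+\frac{\|\xi\|^r}{|\Phi_1(\xi)|}\Bigr).
\]
For all but $o(A^{2N})$ pairs $(f,g)\in\cF_{2A}\times\cF_{A/m}$, the error term is $o(\log A)$ and the content of $(f,g)$ is $A^{o(1)}$. This follows from \eqref{eq:ekedahl} and the fact that $\Phi_1=0$ has measure zero at each place. For such pairs we obtain
\[
0<|\Phi(f,g)|\leq A^{2N+2}\rad\Phi(f,g).
\]
Each index $i$ with $f+ig\in\mathcal E$ contributes a factor greater than $A$ to $|\Phi|/\rad\Phi$. So there are at most $2N+2$ such indices.

On the other hand, any choice of $i$, of $g\in\cF_{A/m}$ and of an element of $\mathcal E$ determines one $f\in\cF_{2A}$ for which $f+ig$ is that element. Therefore
\[
m\,\#\mathcal E\,\#\cF_{A/m}\leq(2N+2)\,\#\cF_{2A}\,\#\cF_{A/m}+o(A^{2N}).
\]
It follows that $\limsup A^{-N}\#\mathcal E\ll1/m$, and we conclude by letting $m\to\infty$.
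\end{proof}

\begin{thebibliography}{DSW}

\bibitem[BHB]{BHB} T.~D. Browning and D.~R. Heath-Brown, \emph{The geometric sieve for quadrics}, Forum Math. 33 (2021), 147--165.

\bibitem[BLS]{BLS} T.~Browning, P.~Le Boudec and W.~Sawin, \emph{The Hasse principle for random Fano hypersurfaces}, Ann. of Math. 197 (2023), 1115--1203.

\bibitem[BZ]{BZ} T.~Browning and A.~Zanoli, \emph{$99.99\%$ of cubic surfaces have a rational point}, arXiv:2611.33932.

\bibitem[CTS]{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{La descente sur les vari\'et\'es rationnelles}, Journ\'ees de g\'eom\'etrie alg\'ebrique d'Angers (1979), Sijthoff \& Noordhoff, 1980, 223--237.

\bibitem[DSW]{DSW} J.~Demeio, S.~Streeter and R.~Winter, \emph{Weak weak approximation and the Hilbert property for degree-two del Pezzo surfaces}, Proc. London Math. Soc. 128 (2024); arXiv:2303.09299.

\bibitem[Kol]{Kol} J.~Koll\'ar, \emph{Looking for rational curves on cubic hypersurfaces} (notes by U.~Derenthal), arXiv:0710.5516.

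\bibitem[MS]{MS} Y.~Matsuzawa and Y.~Suzuki, \emph{Distribution of rational points on random Fano hypersurfaces}, arXiv:2310.13408.

\bibitem[PS]{PS} B.~Poonen and M.~Stoll, \emph{The valuation of the discriminant of a hypersurface}, preprint.

\bibitem[PV]{PV} B.~Poonen and J.~F. Voloch, \emph{Random Diophantine equations}, Progr. Math. 226, Birkh\"auser, 2004, 175--184.

\bibitem[Sch]{Sch} W.~M. Schmidt, \emph{Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height}, Duke Math. J. 35 (1968), 327--339.

\bibitem[SD62]{SD62} H.~P.~F. Swinnerton-Dyer, \emph{Two special cubic surfaces}, Mathematika 9 (1962), 54--56.

\bibitem[SD01]{SD01} H.~P.~F. Swinnerton-Dyer, \emph{Weak approximation and $R$-equivalence on cubic surfaces}, Progr. Math. 199, Birkh\"auser, 2001, 357--404.

\bibitem[SS]{SS} P.~Salberger and A.~N. Skorobogatov, \emph{Weak approximation for surfaces defined by two quadratic forms}, Duke Math. J. 63 (1991), 517--536.

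\bibitem[STV]{STV} C.~Salgado, D.~Testa and A.~V\'arilly-Alvarado, \emph{On the unirationality of del Pezzo surfaces of degree 2}, J. London Math. Soc. 90 (2014), 121--139.

\bibitem[Voj]{Voj} P.~Vojta, \emph{A more general $abc$ conjecture}, Internat. Math. Res. Notices 1998, no.~21, 1103--1116.

\bibitem[Zan]{Zan} A.~Zanoli, \emph{Average density of rational points on quartic surfaces}, arXiv:2611.32640.

\end{thebibliography}

\end{document}
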